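\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bdd}{\partial}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Fibered disks and slice vs ribbon]{Fibered slice disks and the Slice-Ribbon Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A knot that bounds a fibered disk in a homology $4$-ball is homotopy-ribbon, even though the given disk need not be. In fact the knot is a component of a link that surgers to $\#_n(S^1\times S^2)$. So it can be a counterexample to the Slice-Ribbon Conjecture only if that link is a counterexample to the Generalized Property R Conjecture.

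It follows that every fibered knot lies above exactly one minimal knot in the strong homotopy-ribbon order. This classifies fibered knots up to fibered concordance.
\end{abstract}

\maketitle

\section{Introduction}

Call a knot $K\subset S^3$ {\em homotopy-ribbon} if it bounds a disk $D$ in a homotopy $4$-ball $B$ for which $\pi_1(S^3-K)\to\pi_1(B-D)$ is onto. Ribbon knots have this property. For fibered knots it is characterized by a theorem of Casson and Gordon \cite{CG}, in terms of the {\em closed monodromy}, that is, the monodromy of the surface bundle obtained by $0$-framed surgery.

\begin{thm}[Casson-Gordon]\label{thm:CG}
A fibered knot is homotopy-ribbon if and only if its closed monodromy extends over a handlebody.
\end{thm}

The Slice-Ribbon Conjecture could fail in two ways. A homotopy-ribbon knot might not be ribbon, or a slice knot might not even be homotopy-ribbon. The potential counterexamples of Gompf, Scharlemann and Thompson \cite{GST} are of the first kind. They come from {\em R-links}, the $n$-component links on which $0$-framed surgery gives $\#_n(S^1\times S^2)$. The Generalized Property R Conjecture says that handle slides turn every R-link into an unlink, and it would make all of these examples ribbon.

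Theorem \ref{thm:CG} suggests a way to look for counterexamples of the second kind. Extend the closed monodromy over some $3$-manifold $M$ other than a handlebody. If the mapping torus has the right homology then it is the exterior of a {\em fibered} slice disk in a homology ball, and if no extension over a handlebody exists then the knot is not ribbon. There is some reason for optimism. The square knot bounds fibered disks for which $\bdd M$ is incompressible in $M$ (Example \ref{ex:square}), and there are knots whose closed monodromy extends over a $3$-manifold but over no handlebody (Example \ref{ex:AT}). Our main result is that the search cannot succeed.

\begin{thm}\label{thm:main}
Suppose $K\subset S^3$ bounds a fibered disk in a homology $4$-ball. Then $K$ is homotopy-ribbon, and is a component of an R-link. In particular, if the Generalized Property R Conjecture is true then $K$ is ribbon.
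\end{thm}

This follows from a statement about surface automorphisms. It reaches the conclusion of Casson and Gordon, for fibered $4$-manifolds, from surjectivity on $H_1$ instead of on $\pi_1$.

\begin{thm}\label{thm:extend}
Let $\Phi$ be an automorphism of a connected $3$-manifold $M$, and let $X$ be its mapping torus. Suppose $\bdd X$ is connected, $b_1(\bdd X)=1$, and $H_1(\bdd X)\to H_1(X)$ is onto. Then $\Phi|\bdd M$ extends over a handlebody.
\end{thm}

The setting is the cobordism theory of surface automorphisms, due to Bonahon \cite{Bo1} and to Edmonds and Ewing \cite{EE}. From Bonahon we take the decomposition of $(M,\Phi)$ along spheres, disks, annuli and tori. That theory decides when an automorphism bounds, but an automorphism that bounds need not bound a handlebody. The new ingredient is a count in mod $2$ cohomology (Proposition \ref{prop:block}), which finds one part of the decomposition whose first homology all comes from $\bdd X$. We discard that part, and show that this either leaves $\Phi|\bdd M$ unchanged or compresses it.

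There is an application to ribbon concordance, where it is an open question whether each concordance class contains a unique minimal knot; see \cite{Go}, \cite{AR}. Write $\le_h$ for strong homotopy-ribbon concordance (Section \ref{sect:concordance}). Agol and Ren remark that two $\le_h$-minimal knots lying below the same fibered knot must be equal, provided they are hyperbolic and of genus at most three \cite[Section 1.2]{AR}. We remove both restrictions.

\begin{thm}\label{thm:unique}
For every fibered knot $K$ there is exactly one $\le_h$-minimal knot $J$ with $J\le_h K$.
\end{thm}

As a result, a slice disk for a knot that is not homotopy-ribbon can never have a fibered knot as its middle level (Corollary \ref{cor:middle}). Also, the group of fibered knots up to fibered concordance can be computed completely (Corollary \ref{cor:group}).

We settle neither the Slice-Ribbon Conjecture nor the Generalized Property R Conjecture. We do not know that a fibered slice knot bounds a fibered disk, nor that the homotopy ball produced by Theorem \ref{thm:main} is standard. Section \ref{sect:AC} shows that the remaining step, from R-links to ribbon links, has an Andrews-Curtis problem built into it.

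Manifolds are smooth, compact and oriented, and automorphisms are orientation-preserving diffeomorphisms. Homology has integer coefficients unless others are shown.

\section{Fibered disks and surface automorphisms}\label{sect:prelim}

A disk $D$ in a homology $4$-ball is {\em fibered} if its exterior fibers over the circle, by a map that restricts to the projection on $D\times S^1$. Then $\bdd D$ is a fibered knot, and its closed monodromy extends over the $3$-dimensional fiber. See \cite{LM} for background.

Denote the mapping torus of $\Phi:M\to M$ by $M_\Phi$, and that of an invariant subset $Z$ by $Z_\Phi$. A connected mapping torus can always be given a connected fiber, by keeping one component of the fiber and using the first return map.

\begin{defin}
Let $M$ be a connected $3$-manifold with non-empty boundary $F$, and let $\Phi$ be an automorphism of $M$. Put $X=M_\Phi$ and $Y=\bdd X=F_\Phi$. The pair $(M,\Phi)$ is {\em admissible} if $H_1(X,Y)=0$ and $b_1(Y)=1$.
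\end{defin}

These are the hypotheses of Theorem \ref{thm:extend}. They hold for the exterior of a fibered disk, since both $H_1(Y)$ and $H_1(X)$ are then infinite cyclic and generated by a meridian. Two examples show what is at stake.

\begin{example}\label{ex:square}
The square knot bounds fibered disks in homotopy $4$-balls for which $\pi_1(Y)\to\pi_1(X)$ is injective and not surjective.
\end{example}

The closed monodromy of the square knot has order $6$ \cite[Section 6]{GST}. The quotient of $F$ is a sphere with cone points of orders $2,2,3,3$, and points of equal order have opposite rotation. Let $t\subset B^3$ be any $2$-string tangle that joins points of equal order. The branched covering $F\to S^2$ extends to a $6$-fold cyclic covering $M\to B^3$ branched over $t$, and the monodromy extends to a covering translation $\Phi$. The group $\pi_1(X)$ is normally generated by $\pi_1(Y)$, hence by a meridian of the knot. So attaching a $2$-handle to $X$ that undoes the surgery gives a homotopy ball, and the cocore is a fibered disk. If $t$ is rational then $M$ is a handlebody. But if no disk separates the strands of $t$ then, by the equivariant loop theorem \cite{MY}, $F$ is incompressible in $M$. Then $\pi_1(F)\to\pi_1(M)$ is injective, and it is not an isomorphism because $H_1(F)\to H_1(M)$ has a kernel.

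\begin{example}\label{ex:AT}
The hypothesis $H_1(X,Y)=0$ cannot be dropped.
\end{example}

Abe and Tagami \cite{AT} give fibered knots $K_0,K_1$ with the same $0$-surgery such that, by Miyazaki's theorem \cite{Mi}, $K_1\#-K_0$ is not homotopy-ribbon. Compressing its closed fiber along the summing curve leaves two surfaces with mirror-image monodromies, and these can be joined by a product. So the closed monodromy extends over a $3$-manifold, but not over a handlebody.

\medskip

The rest of this section collects some elementary reductions.

\begin{lemma}\label{lemma:wang}
Let $\Psi$ be an automorphism of a connected $3$-manifold $N$, and let $R\subset\bdd N$ be a non-empty invariant subsurface. Then $H_1(N_\Psi,R_\Psi)$ is the cokernel of $\Psi_*-1$ on $H_1(N,R)$. If it vanishes, then
\begin{enumerate}
\item $R$ is connected;
\item $\Psi_*-1$ is an automorphism of each invariant subgroup of $H_1(N,R)$; and
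\item neither $1$ nor $-1$ is an eigenvalue of $\Psi_*$ on $H_1(N,R;\Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is the Wang sequence, since $H_0(N,R)=0$. The group $H_1(N,R)$ maps onto $\widetilde H_0(R)$. There $\Psi_*-1$ has infinite cokernel if the components of $R$ fall into several orbits, and cokernel $\Z_k$ if they form one orbit of length $k$. This gives (1). A surjective endomorphism of a finitely generated abelian group is injective. Applying this to $H_1(N,R)$ and to its quotient by the subgroup gives (2). Finally, the characteristic polynomial of $\Psi_*$ takes the value $\pm1$ at $1$, and so an odd value at $-1$.
\end{proof}

In particular the surface $F$ of an admissible pair is connected.

\begin{lemma}\label{lemma:excise}
Suppose $H_1(X,Y)=0$, and $X'\subset X$ is a $4$-dimensional submanifold such that $Z=Y\cup\overline{X-X'}$ is connected. Then $H_1(X',\bdd X')=0$.
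\end{lemma}

\begin{proof}
By excision this group is $H_1(X,Z)$, which is a quotient of $H_1(X,Y)$.
\end{proof}

Suppose $Y$ is a closed connected surface bundle over the circle with $b_1(Y)=1$. The fundamental group of its connected fiber is the kernel of $\pi_1(Y)\to H_1(Y;\Q)$. So $Y$ alone determines the genus $g(Y)$ of the fiber, and determines the monodromy up to isotopy, conjugation and inversion. Say that $Y$ is {\em extendable} if this monodromy extends over a handlebody. Our goal is to show that the boundary $Y$ of an admissible pair is extendable.

\begin{lemma}\label{lemma:compress}
Suppose $Y=F_\Phi$ has $b_1(Y)=1$, and $\Phi|F$ extends over a compression body $C$ with $\bdd_+C=F$. Then each component of the mapping torus of $\bdd_-C$ has $b_1=1$. If all of these components are extendable then so is $Y$.
\end{lemma}

\begin{proof}
The space $H_1(\bdd_-C;\Q)$ injects into $H_1(C;\Q)$, which is a quotient of $H_1(F;\Q)$. So $1$ is not an eigenvalue on $H_1(\bdd_-C;\Q)$, and this is the first statement. For the second, note that filling in $\bdd_-C$ with handlebodies turns $C$ into a handlebody.
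\end{proof}

\begin{lemma}\label{lemma:irred}
If $(M,\Phi)$ is admissible and $F$ is not a sphere, then there is an admissible pair $(M_0,\Phi_0)$ with the same $Y$ and with $M_0$ irreducible.
\end{lemma}

\begin{proof}
Let $M_0$ be the prime summand of $M$ that contains $F$, and regard $H_1(M_0,F)$ as a subgroup of $H_1(M,F)$. Up to isotopy, any automorphism of $M$ is a composition of maps that preserve the summands, interchanges of homeomorphic summands, spins of $S^1\times S^2$ summands, and slides \cite{Mc}. A map of the first kind restricts to an automorphism of $M_0$. The maps of the other three kinds are the identity on the punctured $M_0$, except near some arcs disjoint from $F$. A relative $1$-cycle can be moved off these arcs, so such maps fix $H_1(M_0,F)$.

Let $\Phi_0$ be the composition of the restrictions to $M_0$ of the maps of the first kind. Then $\Phi_0|F$ is isotopic to $\Phi|F$, and $\Phi_*$ agrees with $(\Phi_0)_*$ on $H_1(M_0,F)$. By Lemma \ref{lemma:wang}(2), $(M_0,\Phi_0)$ is admissible.
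\end{proof}

\section{Splitting along annuli}\label{sect:annuli}

Throughout this section and the next, $(M,\Phi)$ is admissible, $M$ is irreducible, and $F$ has genus at least two. We use a loose version of the characteristic decomposition, chosen so that it survives the removal of a piece.

\begin{defin}\label{def:system}
A {\em splitting system} is a $\Phi$-invariant disjoint union of tori in the interior of $M$ and properly embedded incompressible annuli, with the following two properties. First, no power of $\Phi$ carries an annulus to itself and exchanges its sides. Second, when $M$ is cut along the system, each piece $P$ that meets $F$ is of one of these types:
\begin{enumerate}[(a)]
\item $P$ is an $I$-bundle over a surface of negative Euler characteristic, and the frontier of $P$ is a union of components of its vertical boundary.
\item $\bdd P$ is a union of tori.
\item $\chi(P)<0$, and the first return map is isotopic, through automorphisms of the pair $(P,P\cap F)$, to a periodic map.
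\end{enumerate}
\end{defin}

\begin{lemma}\label{lemma:JSJ}
If $F$ is incompressible then, after an isotopy of $\Phi$, there is a splitting system.
\end{lemma}

\begin{proof}
The frontier of the characteristic submanifold \cite{JS}, \cite{Jo} is a union of essential annuli and tori. It is unique up to isotopy, so we can assume it is invariant. A piece that meets $F$ is an $I$-bundle as in (a), or is Seifert fibered, or else, after its frontier is deleted, has a complete hyperbolic metric of finite volume with geodesic boundary. The last statement is Thurston's theorem; see \cite{Bo2}. In that case Mostow rigidity and Waldhausen's theorem make the first return map isotopic to an isometry, which has finite order. Finally, replace each annulus by two parallel copies. The new pieces are solid tori, and sides are no longer exchanged.
\end{proof}

Fix a splitting system. Call the mapping torus of an orbit of its annuli a {\em wall}. A wall $W$ is two-sided in $X$. It is $T^2\times I$ if the first return map preserves the ends of the annulus, and is the orientable $I$-bundle over the Klein bottle if the ends are exchanged. We speak of {\em torus walls} and {\em Klein walls}. By duality, for $p$ prime,
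\begin{equation}\label{eq:wall}
\dim H^1(W,\bdd W;\Z_p)=
\begin{cases}0&\text{if $W$ is a Klein wall and $p$ is odd,}\\ 1&\text{otherwise.}\end{cases}
\end{equation}
The walls cut $X$ into {\em blocks} $X_v$. (We do not cut along the tori of the system here.) Put $Y_v=X_v\cap Y$. Let $\xi\in H^1(X;\Q)$ be the class of the fibration. By admissibility it spans both $H^1(X;\Q)$ and $H^1(Y;\Q)$.

\begin{lemma}\label{lemma:separate}
Each wall separates $X$. Each embedded torus in $Y$ on which $\xi$ is non-zero separates $Y$.
\end{lemma}

\begin{proof}
A non-separating two-sided hypersurface is dual to a non-zero rational class that vanishes on the hypersurface itself. That class would be a multiple of $\xi$. But $\xi$ is non-zero on every wall.
\end{proof}

So there is one more block than there are walls. This imbalance drives the whole proof.

\begin{prop}\label{prop:block}
Some block has $H_1(X_v,Y_v)=0$.
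\end{prop}

\begin{proof}
Since $H^1(X,Y;\Z_2)=0$, the Mayer-Vietoris sequence gives an injection
$$\bigoplus_v H^1(X_v,Y_v;\Z_2)\longrightarrow\bigoplus_W H^1(W,\bdd W;\Z_2).$$
By (\ref{eq:wall}) the dimension of the right side is the number of walls. Hence $H^1(X_v,Y_v;\Z_2)=0$ for some $v$. In particular $Y_v$ is connected.

Let $W_e$ run over the walls adjacent to this block. Let $X_e$ be the whole side of $W_e$ that does not contain $X_v$, and put $Y_e=X_e\cap Y$. For an odd prime $p$ there is again an injection
$$H^1(X_v,Y_v;\Z_p)\oplus\bigoplus_e H^1(X_e,Y_e;\Z_p)\longrightarrow\bigoplus_e H^1(W_e,\bdd W_e;\Z_p).$$
The dimension of the right side is now the number of torus walls among the $W_e$. If $W_e$ is a torus wall then each of its two boundary tori separates $Y$, by Lemma \ref{lemma:separate}. Since $Y_v$ is connected, $Y_e$ cannot be, and so $H^1(X_e,Y_e;\Z_p)\neq0$. These groups use up the available dimension, and $H^1(X_v,Y_v;\Z_p)=0$. Thus $H_1(X_v,Y_v)$ has no quotient of prime order.
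\end{proof}

Fix such a block, and keep the notation $W_e,X_e,Y_e$. Each $X_e$ is a connected mapping torus, and Lemma \ref{lemma:excise} gives
\begin{equation}\label{eq:far}
H_1(X_e,\bdd X_e)=0.
\end{equation}
Write $X_v=N_\Psi$, where $N\subset M$ is connected and $\Psi$ is the first return map, and let $R=N\cap F$. By Lemma \ref{lemma:wang}, $R$ is connected. The rest of $\bdd N$ is a union $A$ of annuli of the system, so $\bdd N$ is connected too. It therefore lies in a single piece $P\subset N$, and $\Psi(P)=P$. We consider in turn the three possible types of $P$.

\begin{lemma}\label{lemma:a}
If $P$ has type (a) then $F$ is compressible in $M$.
\end{lemma}

\begin{proof}
Here $P=N$. If $A$ were the whole vertical boundary then $R$ would be the associated $\bdd I$-bundle. Since $R$ is connected we would have $H_1(N,R)=\Z_2$, on which $\Psi_*-1$ vanishes. This contradicts Lemma \ref{lemma:wang}. So some vertical annulus lies in $F$. Take an essential arc in the base with both ends on the corresponding boundary circle. The vertical disk over this arc has boundary essential in $R$, hence in $F$, because the curves $\bdd R$ are essential in $F$.
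\end{proof}

\begin{lemma}\label{lemma:b}
If $P$ has type (b) then there is an admissible pair $(M',\Phi')$ with the same $Y$, such that $M'$ is irreducible and has a splitting system with fewer annuli.
\end{lemma}

\begin{proof}
Now $\bdd N$ is a torus. Since $R$ is connected and $F$ is not a torus, each of $R$ and $A$ is a single annulus. Let $c\in H_1(\bdd N)$ be the class of their core. Then $\Psi_*c=\epsilon c$ with $\epsilon=\pm1$.

We claim that $\Psi_*=\epsilon$ on all of $H_1(\bdd N)$. If not, $c$ spans the only invariant line in $H_1(\bdd N;\Q)$, and so it spans the kernel of $H_1(\bdd N;\Q)\to H_1(N;\Q)$. Then $H_1(N;\Q)$ injects into $H_1(N,R;\Q)$. It contains the image of $H_1(\bdd N;\Q)$, a line on which $\Psi_*=\epsilon$. This contradicts Lemma \ref{lemma:wang}(3).

So, after an isotopy of $\Phi$ that preserves the system, we can identify $\bdd N$ with $\R^2/\Z^2$ in such a way that $R=\{|y|\le\frac14\}$ and $\Psi(x,y)=(\epsilon x,\epsilon y)$. The reflection $(x,y)\mapsto(x,\frac12-y)$ commutes with $\Psi$, carries $R$ to $A$, and fixes $\bdd R$ pointwise.

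Obtain $M'$ from $M$ by removing all the translates of $N$, and let $\Phi'=\Phi|M'$. Each translate is attached along one annulus, so $M'$ is connected, and it is irreducible because $M$ is. Its boundary is obtained from $F$ by replacing the translates of $R$ with those of $A$. The reflection shows that $\Phi'|\bdd M'$ is conjugate to $\Phi|F$. By (\ref{eq:far}) the new pair is admissible. The annuli and tori that remain in $M'$, other than the translates of $A$, form a splitting system, since each type in Definition \ref{def:system} is preserved when an invariant set of frontier annuli becomes part of $F$.
\end{proof}

\section{The periodic case}\label{sect:periodic}

When $P$ has type (c), $F$ may well be incompressible in $M$, as in Example \ref{ex:square}. We compress it outside $M$ instead.

\begin{prop}\label{prop:c}
If $P$ has type (c) then $\Phi|F$ extends over a compression body $C$ such that each component of the mapping torus of $\bdd_-C$ is homeomorphic to one of the $\bdd X_e$. Each component of $\bdd_-C$ has lower genus than $F$.
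\end{prop}

Isotope $\Phi$ so that $\Psi|P$ is periodic. The first step is to dispose of the tori in $\bdd P$.

\begin{lemma}\label{lemma:fill}
The tori in $\bdd P-\bdd N$ can be filled with solid tori, giving a manifold $\hat P$ over which $\Psi|P$ extends periodically, so that the mapping torus $\hat X$ of the extension has $H^1(\hat X;\Z_2)\to H^1(Y_v;\Z_2)$ injective.
\end{lemma}

\begin{proof}
Let $T$ be one of the tori and let $Z\subset X$ be the mapping torus of its orbit. Then $Z$ is two-sided and separates $X$. Otherwise intersection with $Z$ would define a non-zero class in $H^1(X;\Z_2)$ that vanishes on $Y$. Let $X_T$ be the side of $Z$ that misses $Y$, so $X_v$ is the union of $P_\Psi$ and the various $X_T$. By Lemma \ref{lemma:excise}, $H_1(X_T,Z)=0$. By Lemma \ref{lemma:wang}(1), the connected fiber $N_T$ of $X_T$ that meets $T$ has boundary exactly $T$.

The first return map on $T$ is periodic, and preserves the line in $H_1(T;\Q)$ that dies in $N_T$. So in suitable linear coordinates it is $z\mapsto\pm z+b$. Such a map extends periodically over every solid torus filling. Choose the filling so that its meridian $m$ generates the kernel of $H_1(T;\Z_2)\to H_1(N_T;\Z_2)$, and fill the other tori in the orbit equivariantly.

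Use $\Z_2$ coefficients for the rest of the proof, and let $\beta_i=\dim H_i(X_T)$. We have $\beta_3=\dim H^1(X_T,Z)=0$ and $\chi(X_T)=0$, so $\beta_2=\beta_1-1$. In the exact sequence
$$0\to H^1(X_T)\to H^1(Z)\to H^2(X_T,Z)\cong H_2(X_T)$$
the group $H^1(Z)$ has dimension $3$. Hence $3\le2\beta_1-1$, and $\beta_1\ge2$. The image of $H^1(X_T)$ lies in the annihilator of $m$, which has dimension $2$, so the two are equal.

Now let $u\in H^1(\hat X)$ vanish on $Y_v$. Since $u$ kills each $m$, its restriction to $P_\Psi$ extends over each $X_T$, hence over $X_v$. As $H^1(X_v,Y_v)=0$, this extension is zero. But $H_1(P_\Psi)\to H_1(\hat X)$ is onto, so $u=0$.
\end{proof}

Let $n$ be the order of $\Psi$ on $\hat P$ and let $O=\hat P/\Psi$. Since the group is cyclic and preserves orientation, $O$ is a $3$-manifold and the branch set $\Sigma\subset O$ is a properly embedded $1$-manifold. The branched covering is determined by a homomorphism $h:H_1(O-\Sigma)\to\Z_n$. The orbits of the suspension flow make $\hat X$ a Seifert fibered space over the orbifold $O$. In particular $\pi_1(\hat X)$ maps onto the orbifold fundamental group of $O$.

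Write $\bdd O=\overline R\cup\overline A$, the images of $R$ and $A$. There is one component of $\overline A$ for each wall $W_e$. For a torus wall the stabilizer of an annulus acts by rotations, and the component is an annulus with no cone points. For a Klein wall the stabilizer is generated by an involution with two fixed points, and the component is a disk with two cone points of order $2$. Call these disks $D_1,\dots,D_k$.

The surface $\overline R$ is planar. For over a non-separating curve in $\overline R$ there would lie a non-separating torus in $Y$ made of orbits of the flow, contrary to Lemma \ref{lemma:separate}.

\begin{lemma}\label{lemma:parity}
The number of cone points of order $2$ in $\overline R$ is even. It is non-zero if $k>0$.
\end{lemma}

\begin{proof}
The arcs of $\Sigma$ pair off the cone points of order $2$ in $\bdd O$, and $2k$ of these points lie in $\overline A$. This proves the first statement.

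Suppose $k>0$ and there are no such points in $\overline R$. Join the two cone points in each $D_j$ by an arc in $D_j$. These arcs, together with the arcs of $\Sigma$ of order $2$, form a non-empty closed $1$-manifold $J$.

Attach $2$-handles to $O$ along the annuli in $\overline A$. Since $\overline R$ is planar the new boundary is a sphere. Cap it off with a ball to get a closed manifold $O^+$. Every loop in $\overline R$ bounds a singular disk whose interior lies in the interior of this ball. So a class in $H^1(O^+;\Z_2)$ pulls back to a class on $\hat X$ that vanishes on $Y_v$. Since $\pi_1(\hat X)\to\pi_1(O^+)$ is onto, Lemma \ref{lemma:fill} shows that $O^+$ is a $\Z_2$-homology sphere.

Mod $2$ linking number with $J$ is therefore defined for loops in the interior of $O-\Sigma$. It is $1$ on the meridians of the arcs of order $2$, and $0$ on the meridians of all other components of $\Sigma$. So it defines a non-trivial homomorphism from the orbifold fundamental group to $\Z_2$, and hence a non-zero class in $H^1(\hat X;\Z_2)$. It vanishes on loops in $\overline R$, because the disks they bound miss $J$. So the class vanishes on $Y_v$, contradicting Lemma \ref{lemma:fill}.
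\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:c}]
Sort the cone points and boundary circles of $\overline R$ as follows.
\begin{itemize}
\item Pair the two boundary circles of each annulus in $\overline A$.
\item Pair the two ends of each arc of $\Sigma$ of order greater than $2$. All such ends lie in $\overline R$.
\item If $k>0$, use Lemma \ref{lemma:parity} to set aside two cone points $q,q'$ of order $2$. Pair the remaining points of order $2$ in any way.
\end{itemize}
Only $q$, $q'$ and the circles $\bdd D_j$ are left unpaired. In the planar surface $\overline R$ choose disjoint curves, one cutting off each pair. The homomorphism $h$ vanishes on each of these curves. For the first two kinds of pair this is because the curve is null-homologous in $O-\Sigma$. For the third it is because $\Z_n$ has at most one element of order $2$. For the same reason $h(\bdd D_j)=0$.

In what remains of $\overline R$, choose nested curves $\gamma_1,\dots,\gamma_{k-1}$, where $\gamma_j$ cuts off $q,\bdd D_1,\dots,\bdd D_j$. Each $h(\gamma_j)$ has order $2$.

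Lift all the chosen curves to $R$, and compress $R$ equivariantly along the lifts. In the quotient, a curve on which $h$ vanishes is replaced by two disks, and each $\gamma_j$ is replaced by two disks that each have a cone point of order $2$. So the quotient of the compressed surface consists of
\begin{itemize}
\item spheres with at most two cone points, which are covered by spheres;
\item for each annulus in $\overline A$, an annulus with the same boundary and no cone points; and
\item for each $D_j$, a disk with the same boundary and two cone points of order $2$.
\end{itemize}
Discard the spheres. What remains of the compressed surface is a union $A'$ of annuli with $\bdd A'=\bdd A$. Its mapping torus has one component $W'_e$ for each wall $W_e$, and $\bdd W'_e=\bdd W_e$.

We claim that $W'_e$ is homeomorphic to $W_e$ rel boundary. For a Klein wall, take a homeomorphism rel boundary between the two quotient disks that matches their cone points. It lifts to an equivariant homeomorphism of the covers, and since the boundary of a disk is connected the lift can be chosen to be the identity on the boundary. For a torus wall, $W_e$ and $W'_e$ are principal circle bundles over annuli that agree on the boundary. Their union is a circle bundle over a torus with a horizontal surface, so it has Euler number zero. Hence a homeomorphism rel boundary between the two annuli lifts to a bundle isomorphism rel boundary.

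Now build $C$ from $F\times I$ by attaching $2$-handles along the $\Phi$-orbits of the lifted curves and capping off all spheres. Then $\Phi|F$ extends over $C$. Each component of the mapping torus of $\bdd_-C$ has the form
$$Y_e\cup W'_e\cong Y_e\cup W_e=\bdd X_e.$$
Finally, each component of $\bdd_-C$ is a union of annuli and of parts of $F$ lying outside the translates of $R$. None of these parts is a disk, and $\chi(R)=2\chi(P)<0$. So the component has Euler characteristic at least $\chi(F)-\chi(R)>\chi(F)$.
\end{proof}

\section{From a fibered disk to a handlebody}

\begin{proof}[Proof of Theorem \ref{thm:extend}]
We show by induction on $g(Y)$ that the boundary $Y$ of an admissible pair is extendable. This is clear if $F$ is a sphere. If $F$ is a torus then $\Phi$ preserves the slope that dies in $H_1(M;\Q)$, and so $\Phi|F$ extends over a solid torus. Assume then that $g(Y)\ge2$ and, by Lemma \ref{lemma:irred}, that $M$ is irreducible.

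\medskip

{\bf Case 1:} $F$ is compressible in $M$.

Let $C\subset M$ be the characteristic compression body of $F$. It is unique up to isotopy \cite[Section 2]{Bo1}, so we can assume $\Phi(C)=C$. By Lemma \ref{lemma:excise}, each component $X'$ of $\overline{X-C_\Phi}$ has $H_1(X',\bdd X')=0$. In particular $\bdd X'$ is a single component of $(\bdd_-C)_\Phi$, and every component arises in this way. By Lemma \ref{lemma:compress}, $b_1(\bdd X')=1$, so $X'$ is the mapping torus of an admissible pair. Since $g(\bdd X')<g(Y)$, each $\bdd X'$ is extendable. By Lemma \ref{lemma:compress} again, so is $Y$.

\medskip

{\bf Case 2:} $F$ is incompressible in $M$.

By Lemma \ref{lemma:JSJ} there is a splitting system. Among all irreducible admissible pairs with boundary $Y$ that have a splitting system, choose the pair and the system to minimize the number of annuli. If the boundary of the new $M$ is compressible, Case 1 applies. Otherwise consider the piece $P$ found in Section \ref{sect:annuli}. It does not have type (a), by Lemma \ref{lemma:a}, or type (b), by Lemma \ref{lemma:b} and minimality.

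So Proposition \ref{prop:c} provides a compression body $C$. Each component of the mapping torus of $\bdd_-C$ has $b_1=1$ by Lemma \ref{lemma:compress}, has lower genus than $Y$, and is homeomorphic to some $\bdd X_e$. By (\ref{eq:far}), $X_e$ is then the mapping torus of an admissible pair. So each component is extendable by induction, and $Y$ is extendable by Lemma \ref{lemma:compress}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The exterior of the disk is the mapping torus of an admissible pair. By Theorem \ref{thm:extend} the closed monodromy of $K$ extends over a handlebody $H$, so $K$ is homotopy-ribbon by Theorem \ref{thm:CG}.

Let $L$ be a link on the fiber of $K$ that bounds a complete system of meridian disks for $H$. Meier and Zupan show that $K\cup L$ is an R-link \cite[Section 2]{MZ}. If handle slides convert it to an unlink, even after a distant unlink is added, then it is ribbon, since $0$-framed slides preserve the class of ribbon links \cite[Section 8]{GST}. Then its component $K$ is ribbon.
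\end{proof}

\section{Ribbon concordance of fibered knots}\label{sect:concordance}

Knots in this section are oriented. Let $U$ be the unknot and $-K$ the reversed mirror image of $K$. Following \cite{AR}, write $J\le_hK$ if there is a concordance from $J$ to $K$ in a homotopy $S^3\times I$ whose exterior is built from that of $J$ by attaching $1$- and $2$-handles. This is a partial order. It is compatible with connected sum, it holds whenever there is a ribbon concordance from $J$ to $K$, and $U\le_hK\#-K$ for every $K$. We need three facts.
\begin{enumerate}[(i)]
\item If $K$ is fibered, then only finitely many knots $J$ satisfy $J\le_hK$, and they are all fibered \cite[Section 1.1 and Corollary 1.11]{AR}.
\item For fibered knots, $J\le_hK$ exactly when the monodromies of $J$ and $K$ extend over a relative compression body that has the fiber of $K$ as its outer boundary and the fiber of $J$ as its inner boundary. The mapping torus is then the exterior of a concordance in a homotopy $S^3\times I$ (\cite{CG}; see \cite[Theorem 1.7]{AR} and its proof). In particular $U\le_hK$ exactly when $K$ is homotopy-ribbon.
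\item If $K_1,\dots,K_m$ are prime, fibered and $\le_h$-minimal, and $U\le_hK_1\#\cdots\#K_m$, then the $K_i$ can be sorted into pairs $\{J,-J\}$. This is a special case of \cite[Theorem 1.13]{AR}, and goes back to Miyazaki \cite{Mi}.
\end{enumerate}

\begin{lemma}\label{lemma:roof}
If $K$ is fibered and $J_0,J_1\le_hK$, then $U\le_hJ_1\#-J_0$.
\end{lemma}

\begin{proof}
Glue the two concordances given by (ii) along $(S^3,K)$. The result is a concordance from $J_0$ to $J_1$ in a homotopy $S^3\times I$, with fibered exterior. Remove a neighborhood of an arc on the concordance that joins its two ends. This leaves a disk for $J_1\#-J_0$ in a homotopy ball, with the same exterior. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
A minimal knot below $K$ exists by (i). Suppose $J_0$ and $J_1$ are two of them. Their prime summands are fibered and minimal. By Lemma \ref{lemma:roof} and (iii), the prime summands of $J_1\#-J_0$ can be sorted into pairs $\{J,-J\}$. No pair lies entirely in $J_1$ or in $-J_0$, since deleting it would give a smaller knot. So $J_0$ and $J_1$ have the same prime summands.
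\end{proof}

Call fibered knots $K_0$ and $K_1$ {\em fibered concordant} if $K_1\#-K_0$ bounds a fibered disk in a homology ball.

\begin{cor}\label{cor:equiv}
For fibered knots $K_0,K_1$ the following are equivalent:
\begin{enumerate}
\item They are fibered concordant.
\item There is a fibered knot $K$ with $K_0,K_1\le_hK$.
\item They lie above the same minimal knot.
\end{enumerate}
\end{cor}

\begin{proof}
Given (1), Theorem \ref{thm:main} shows that $K=K_1\#-K_0\#K_0$ satisfies (2). Theorem \ref{thm:unique} shows that (2) implies (3). Given (3), glue the two concordances from (ii) along the minimal knot, and obtain a fibered disk as in Lemma \ref{lemma:roof}.
\end{proof}

So fibered concordance is an equivalence relation. By (2) it respects connected sum, and the classes form a group. The prime minimal knots generate it, and (iii) lists the relations among them:

\begin{cor}\label{cor:group}
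The group of fibered knots up to fibered concordance is a direct sum of cyclic groups, one for each set $\{J,-J\}$ with $J$ prime, fibered and $\le_h$-minimal. The summand is $\Z_2$ if $J=-J$ and is $\Z$ otherwise.
\end{cor}

Any slice disk for a knot $J$ in $B^4$ can be arranged to have a connected {\em middle level} $K$, which divides it into a ribbon disk for $K$ and a ribbon concordance from $J$ to $K$. Then $U,J\le_hK$, and Lemma \ref{lemma:roof} gives:

\begin{cor}\label{cor:middle}
If some slice disk for $J$ has a fibered middle level, then $J$ is homotopy-ribbon.
\end{cor}

Agol and Ren ask whether two concordant fibered knots always lie below a common fibered knot \cite[Question 1.15]{AR}. By Corollary \ref{cor:equiv} and Theorem \ref{thm:main}, the answer for $\le_h$ is yes if and only if every fibered slice knot is homotopy-ribbon.

\section{Homotopy-ribbon but not ribbon?}\label{sect:AC}

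Theorem \ref{thm:main} leaves the question of whether R-links are ribbon. An $n$-component R-link $L$ determines a balanced presentation $\mathcal P(L)=\langle x_1,\dots,x_n\mid r_1,\dots,r_n\rangle$ of the trivial group. The $x_i$ are a basis for the fundamental group of the surgered manifold, and the $r_i$ are meridians of $L$. If $L$ slides to an unlink then $\mathcal P(L)$ is Andrews-Curtis trivial \cite[Section 7]{GST}. As there, Andrews-Curtis moves include changes of basis, and the addition or removal of a generator together with a relator equal to it.

It is suggested in \cite[Section 8]{GST} that $L$ might be ribbon anyway, by means of disks whose complement has a group that is not free. We close by observing that this cannot happen, and that a weaker Andrews-Curtis condition is unavoidable. See \cite{CL} for closely related ideas.

\begin{prop}\label{prop:AC}
Suppose the R-link $L$ is ribbon. Then the complement of any system of ribbon disks for $L$ has free fundamental group. Moreover there is a balanced presentation $\mathcal P'$ of the trivial group whose disjoint union with $\mathcal P(L)$ is Andrews-Curtis trivial.
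\end{prop}

\begin{proof}
Let $G$ be the group of the complement of the disks. The free group on the $x_i$ maps onto $G$, inducing an isomorphism on $H_1$, and $H_2(G)=0$. By Stallings' theorem \cite{St} the map is an isomorphism on each lower central quotient. Free groups are residually nilpotent, so the map is an isomorphism.

The minima and saddles of the disks give a presentation of $G$ with generators $m_1,\dots,m_{n+k}$ and $k$ relators. Each relator makes one generator conjugate to another, in the pattern of a forest with $n$ trees. Adjoin one generator from each tree as a new relator. Working outward along the trees shows that the resulting presentation is Andrews-Curtis trivial.

Now add the generators $x_i$, each with a relator that expresses it in terms of the $m_j$. In $G$ each $m_j$ equals a word $v_j(x)$. Change basis, replacing $m_j$ by $z_j=m_jv_j(x)^{-1}$. This turns the presentation of $G$ into $\langle x,z\mid s_1,\dots,s_{n+k}\rangle$, where the $s_j$ have the same normal closure as the $z_j$. The $n$ adjoined relators are conjugate in $G$ to the $r_i^{\pm1}$, so the $s_j$ can be used to replace them by the $r_i$. The $r_i$ normally generate the free group on the $x_i$, so they can then be used to delete every letter $x_i$ from the $s_j$. What remains is the disjoint union of $\mathcal P(L)$ and $\mathcal P'=\langle z\mid s_j(1,z)\rangle$.
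\end{proof}

Thus the Slice-Ribbon Conjecture for links implies that each presentation $\langle x,y\mid yxy=xyx,\ x^{n+1}=y^n\rangle$, which comes from the link $L_{n,1}$ of \cite{GST}, has an inverse up to Andrews-Curtis moves. Two questions remain.

\bigskip

{\em Question One:} Does every fibered slice knot bound a fibered disk in some homology ball?

\bigskip

{\em Question Two:} Is there an R-link whose presentation has no such inverse?

\bigskip

A negative answer to either would disprove the Slice-Ribbon Conjecture, for knots in the first case and for links in the second.

\begin{thebibliography}{GST}

\bibitem[AT]{AT} T. Abe and K. Tagami, Fibered knots with the same $0$-surgery and the slice-ribbon conjecture, {\em Math. Res. Lett.} {\bf 23} (2016), 303--323.

\bibitem[AR]{AR} I. Agol and Q. Ren, Ribbon concordance of fibered knots and compressions of surface homeomorphisms, arXiv:2603.10884.

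\bibitem[Bo1]{Bo1} F. Bonahon, Cobordism of automorphisms of surfaces, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 16} (1983), 237--270.

\bibitem[Bo2]{Bo2} F. Bonahon, Geometric structures on $3$-manifolds, in {\em Handbook of Geometric Topology}, North-Holland, 2002, 93--164.

\bibitem[CG]{CG} A. Casson and C. McA. Gordon, A loop theorem for duality spaces and fibred ribbon knots, {\em Invent. Math.} {\bf 74} (1983), 119--137.

\bibitem[CL]{CL} T. Cochran and J. Levine, Homology boundary links and the Andrews-Curtis conjecture, {\em Topology} {\bf 30} (1991), 231--239.

\bibitem[EE]{EE} A. Edmonds and J. Ewing, Remarks on the cobordism group of surface diffeomorphisms, {\em Math. Ann.} {\bf 259} (1982), 497--504.

\bibitem[GST]{GST} R. Gompf, M. Scharlemann and A. Thompson, Fibered knots and potential counterexamples to the Property 2R and Slice-Ribbon Conjectures, {\em Geom. Topol.} {\bf 14} (2010), 2305--2347; arXiv:1103.1601.

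\bibitem[Go]{Go} C. McA. Gordon, Ribbon concordance of knots in the $3$-sphere, {\em Math. Ann.} {\bf 257} (1981), 157--170.

\bibitem[JS]{JS} W. Jaco and P. Shalen, Seifert fibered spaces in $3$-manifolds, {\em Mem. Amer. Math. Soc.} {\bf 21} (1979), no. 220.

\bibitem[Jo]{Jo} K. Johannson, {\em Homotopy Equivalences of $3$-Manifolds with Boundaries}, Lecture Notes in Math. {\bf 761}, Springer, 1979.

\bibitem[LM]{LM} K. Larson and J. Meier, Fibered ribbon disks, {\em J. Knot Theory Ramifications} {\bf 24} (2015); arXiv:1410.4854.

\bibitem[Mc]{Mc} D. McCullough, Mappings of reducible $3$-manifolds, in {\em Geometric and Algebraic Topology}, Banach Center Publ. {\bf 18} (1986), 61--76.

\bibitem[MY]{MY} W. Meeks and S.-T. Yau, The equivariant Dehn's lemma and loop theorem, {\em Comment. Math. Helv.} {\bf 56} (1981), 225--239.

\bibitem[MZ]{MZ} J. Meier and A. Zupan, Generalized square knots and homotopy $4$-spheres, {\em J. Differential Geom.} {\bf 122} (2022), 69--129.

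\bibitem[Mi]{Mi} K. Miyazaki, Nonsimple, ribbon fibered knots, {\em Trans. Amer. Math. Soc.} {\bf 341} (1994), 1--44.

\bibitem[St]{St} J. Stallings, Homology and central series of groups, {\em J. Algebra} {\bf 2} (1965), 170--181.

\end{thebibliography}

\end{document}
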